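# An Optimal Berry–Esseen Theorem for Sign Patterns and the Query Complexity of Testing Majorities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem for the joint signs of $q$ linear forms in $n$ independent variables, with no assumption on how the forms are correlated. Suppose that the variables are subgaussian and share their first three moments with a standard Gaussian. Then the sign pattern is within total variation distance $O(\sum_i\|a_i\|_\infty/\|a_i\|_2)$ of its Gaussian counterpart, where $a_i$ is the coefficient vector of the $i$th form. For $\pm1$ coefficients the bound is $O(q/\sqrt n)$, which is optimal. We deduce that the non-adaptive query complexity of testing signed majorities is $\Theta(\sqrt n)$ at every fixed distance below $1/2$. The best previous lower bound was $\Omega(n^{1/12})$. We also show that non-adaptively testing isomorphism to the majority of $k\le(1-\delta)n$ variables takes $\Theta(\sqrt k)$ queries. In addition, we prove $\Omega(\sqrt n)$ non-adaptive lower bounds for testing halfspaces with weights from a fixed finite set and for testing monotonicity of halfspaces. The proof is a Lindeberg replacement in which the order of replacement depends on the values already drawn.

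## 1 Introduction

> *"[K]nown results tend to focus on measuring the difference between probability distributions vis-a-vis convex sets; whereas, we are interested in more specialized sets, unions of orthants."*
>
> — Gopalan, O'Donnell, Wu and Zuckerman, *Fooling Functions of Halfspaces under Product Distributions*

How much do the outputs of a linear classifier reveal about its weights? Suppose that we can evaluate an unknown function $f:\{\pm1\}^n\to\{\pm1\}$ at $q$ points chosen in advance. We wish to decide whether it is a *signed majority*, $f(x)=\operatorname{sign}(\pm x_1\pm\dots\pm x_n)$, or is far from every such function.

General halfspaces can be tested with a number of queries that does not depend on $n$ [17], but signed majorities are harder. Matulef, O'Donnell, Rubinfeld and Servedio [16] gave a non-adaptive tester with $O(\sqrt n)$ queries and a lower bound of $\Omega(\log n)$. Ron and Servedio [18] raised the lower bound to $\Omega(n^{1/12})$. To our knowledge, this gap has remained open.

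The lower bound is a question in probability. If the queries are the rows of a matrix $A$ and the weights are a random vector $w$, then the tester sees the *sign pattern* $\operatorname{sign}(Aw)$. We must show that its law barely changes when the law of the weights changes. Three features make this difficult:

1. *Arbitrary test sets:* The tester may accept any union of the $2^q$ orthants, so theorems for convex sets do not apply.
2. *Arbitrary correlations:* The rows may be linearly dependent, or may differ in a single entry. The vector $Aw$ can then reveal individual weights exactly.
3. *Few matching moments:* A uniform random sign is determined by its first four moments. Any other law can match at most three of them.

In this paper, we prove a central limit theorem that handles all three features and has the optimal error rate. Table 1 lists the consequences.

| Problem | Previous bound | This paper |
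|---|---|---|
| Distance between sign patterns, $A\in\{\pm1\}^{q\times n}$ | $O(q^{5/4}n^{-1/4}\sqrt{\log n})$ [6] | $O(q/\sqrt n)$, optimal |
| Testing signed majorities | $\Omega(n^{1/12})$ [18], $O(\sqrt n)$ [16] | $\Theta(\sqrt n)$ |
| Testing isomorphism to majority on $k\le(1-\delta)n$ variables | $\Omega(k^{1/12})$ [1] | $\Theta(\sqrt k)$ |
| Testing monotonicity of a halfspace | $\Omega(n^{1/2-c})$ for each $c>0$ [5] | $\Omega(\sqrt n)$ |

*Table 1: The first row compares uniform signs with Gaussians. The other rows concern non-adaptive testers with two-sided error at constant distance.*

### 1.1 Related Work

Gopalan, O'Donnell, Wu and Zuckerman [11] proved a Berry–Esseen theorem for unions of orthants that allows singular covariance matrices. Versions of it underlie the bounds with exponent $1/12$ in [1] and [18]. Chen, Servedio and Tan [6] derived the stronger bound in Table 1 from the Wasserstein central limit theorem of Valiant and Valiant [20]. Their bound is nontrivial for $q$ up to about $n^{1/5}$. Both theorems cover general independent vector summands, while ours concerns scalar multiples of fixed vectors. For a single orthant, the dependence on $q$ can be made polylogarithmic [12]. Theorem 3 shows that this is impossible for unions.

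Chen, De, Servedio and Tan [5] reach $q=n^{1/2-c}$ for specially constructed weight distributions. They match a number of moments that grows as $c\to0$, so their result does not apply to signed majorities. It gives a lower bound for testing monotonicity of halfspaces at a distance that depends on $c$. For monotonicity of general Boolean functions, lower bounds of $\tilde\Omega(\sqrt n)$ non-adaptive queries [8] and $\Omega(n^{1/2-c})$ adaptive queries [4] are known, but the hard functions there are not halfspaces. Non-adaptivity is essential in our setting. Signed majorities [18] and monotonicity of halfspaces [7] can both be tested with $\operatorname{polylog}(n)$ adaptive queries.

Our proof uses several existing ideas. Replacing one summand at a time is Lindeberg's method, and combining it with induction and with smoothing by the remaining Gaussian summands is classical (see [3]). The Hermite calculation in Lemma 2 is the one used for hidden-direction distributions by Diakonikolas, Kane and Stewart [9]. Setting aside rows whose signs are already decided is also a familiar device. It appears, for example, as data reduction in [19], and a different pruning of queries is used in [5]. The new ingredients are the adaptive choice of the coordinate to replace and a margin potential that pays for every step of the induction.

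## 2 Framework

Let $A$ be a real $q\times n$ matrix with rows $a_1,\dots,a_q$, and let $y\in\mathbb R^q$. We set $\operatorname{sign}(t)=1$ for $t\ge0$ and $\operatorname{sign}(t)=-1$ otherwise, and apply this function to vectors entrywise. The letter $g$ denotes a standard Gaussian vector, independent of everything else. Logarithms are natural.

For $B\ge1$, a random variable $\xi$ is *$B$-subgaussian* if $\mathbb Ee^{t\xi}\le e^{B^2t^2/2}$ for all real $t$. By Hoeffding's lemma, this holds if $\mathbb E\xi=0$ and $|\xi|\le B$.

For $m\in\{2,3\}$, a random vector $w\in\mathbb R^n$ is *$(B,m)$-admissible* if its coordinates are independent, are $B$-subgaussian, and have the same first $m$ moments as a standard Gaussian. The coordinates need not be identically distributed. A uniform vector in $\{\pm1\}^n$ is $(1,3)$-admissible.

We wish to bound the total variation distance
$$\Delta(A,y,w)=d_{\rm TV}\big(\operatorname{sign}(y+Aw),\ \operatorname{sign}(y+Ag)\big).$$
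Our bounds involve the *regularity* $\tau(a)=\|a\|_\infty/\|a\|_2$ of a nonzero vector and the *margin potential*
$$M_p(A,y,w)=\sum_{i=1}^q\mathbb E\big(1+|y_i+\langle a_i,w\rangle|\big)^{-p}.$$
The potential depends only on the laws of the individual forms.

### 2.1 The Testing Model

The distance between two functions $f,h:\{\pm1\}^n\to\{\pm1\}$ is $\operatorname{dist}(f,h)=\Pr[f(x)\ne h(x)]$ for uniform $x$. An *$\varepsilon$-tester* for a class accepts each member with probability at least $2/3$. It rejects, with probability at least $2/3$, each function that is *$\varepsilon$-far* from the class, meaning at distance more than $\varepsilon$ from every member. A tester is *non-adaptive* if it chooses all of its queries before it sees any answer. We write $f_a(x)=\operatorname{sign}\langle a,x\rangle$.

### 2.2 Standard Facts

- **Berry–Esseen theorem.** Let $X_j$ be independent and centered, with $\sum_j\mathbb EX_j^2=\sigma^2>0$. The distribution functions of $\sum_jX_j$ and $N(0,\sigma^2)$ differ everywhere by at most $\sigma^{-3}\sum_j\mathbb E|X_j|^3$.
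- **Hermite identities.** Let $h_0,h_1,\dots$ be the orthonormal Hermite polynomials. For complex $t$ and unit vectors $u,v$,
$$\mathbb E\big[e^{tg_1}h_d(g_1)\big]=e^{t^2/2}\frac{t^d}{\sqrt{d!}},\qquad \mathbb E\big[h_d(\langle u,g\rangle)\,h_{d'}(\langle v,g\rangle)\big]=\mathbf 1[d=d']\,\langle u,v\rangle^d.\tag{1}$$
- **Harris inequality** [13]. Under the uniform measure on $\{\pm1\}^n$, an increasing event and a decreasing event have nonpositive correlation.
- **Hypergeometric laws** [21]. Every hypergeometric random variable has the law of a sum of independent Bernoulli variables.

## 3 Methods to Replace One Coordinate

Let $g^{(j)}$ be the vector obtained from $g$ by replacing $g_j$ with $w_j$. This section gives two tools for comparing $g^{(j)}$ with $g$, which we call *row screening* and *column selection*.

### 3.1 Row Screening

When $|y_i|$ is much larger than $\sqrt n$, the $i$th sign is nearly decided. The potential controls both the number of undecided rows and the cost of freezing the others.

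**Lemma 1 (Row Screening).** *Let $A\in[-1,1]^{q\times n}$, let $w$ be $(B,2)$-admissible, and let $1\le p\le2$. Put $M=M_p(A,y,w)$ and*
$$r_n=4B\sqrt{n\log(en)},\qquad R=\{i:|y_i|\le r_n\}.$$
*Then $|R|\le(3r_n)^pM$. Moreover, every random vector $z$ with independent $B$-subgaussian coordinates satisfies*
$$\Pr\big[\operatorname{sign}(y_i+\langle a_i,z\rangle)\ne\operatorname{sign}(y_i)\text{ for some }i\notin R\big]\le B^2n^{-3}M.$$

*Proof:* See Appendix A.

### 3.2 Column Selection

After screening, a function of the sign pattern depends on only a few linear forms. Such a function may still be very sensitive to some coordinates, but it cannot be sensitive to all of them.

**Lemma 2 (Column Selection).** *Let $w\in\mathbb R^n$ be $(B,m)$-admissible. Let $P$ be an orthogonal projection of $\mathbb R^n$ with rank at most $s$, where $s\le n/(16B^2)$. Let $G:\mathbb R^n\to[0,1]$ be measurable, with $G(z)=G(Pz)$ for all $z$. Then some index $j$ satisfies*
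$$\big|\mathbb EG(g^{(j)})-\mathbb EG(g)\big|\le48B^4\,\frac{s^{m/2}}{n^{(m+1)/2}}.$$

*Proof:* See Appendix A.

### 3.3 Discussion

We use the two lemmas in alternation. We screen the rows, select a column, replace its coordinate, and absorb the new value into $y$. The next round screens all of the rows afresh. Thus the order of replacement is random, and a coordinate that the undecided rows could isolate is postponed.

Suppose that $m=3$ and $p=5/4$. When $k$ Gaussian coordinates remain, at most about $Mk^{5/8}$ rows are undecided. The next replacement then costs about $Mk^{-17/16}$, up to logarithms. These costs are summable, so the final bound loses no factor that depends on $n$.

## 4 Margin Bounds and Berry–Esseen Bounds

### 4.1 Margin Bounds

Our first theorem says that a sign pattern is close to Gaussian whenever few of the forms come close to zero.

**Theorem 1 (Margin Bound).** *For every $B\ge1$ there is a constant $C_B$ such that the following hold for all $q,n\ge1$, all $A\in[-1,1]^{q\times n}$ and all $y\in\mathbb R^q$.*

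*(a) If $w$ is $(B,3)$-admissible, then $\Delta(A,y,w)\le C_B\,M_{5/4}(A,y,w)$.*

*(b) If $w$ is $(B,2)$-admissible, then $\Delta(A,y,w)\le C_B\log^{3/2}(en)\,M_1(A,y,w)$.*

*Proof:* See Appendix A.

Theorem 1 permits sparse rows and zero rows, which we need in Section 5.2.

### 4.2 Berry–Esseen Bounds

Estimating the potential one row at a time gives our main result.

**Theorem 2 (Berry–Esseen Bound for Sign Patterns).** *For every $B\ge1$ there is a constant $C_B$ such that, for every matrix $A$ with nonzero rows, every $y$, and every $(B,3)$-admissible $w$,*
$$\Delta(A,y,w)\le C_B\sum_{i=1}^q\tau(a_i).$$
*In particular, $\Delta(A,y,w)\le C_B\,q/\sqrt n$ when $A\in\{\pm1\}^{q\times n}$. If $w$ is only $(B,2)$-admissible, then these bounds hold with an extra factor of $\log^{5/2}(en)$.*

*Proof:* See Appendix A.

For a single form, the classical theorem gives error $O(\tau(a_i))$. Theorem 2 bounds the error of the whole joint law by the sum of these one-dimensional bounds. The dependence on both $q$ and $n$ is best possible.

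**Theorem 3 (Optimality of the Rate).** *Let $n\ge4$ be a power of two, let $2\le q\le\sqrt n$, and let $w$ be uniform on $\{\pm1\}^n$. Some $A\in\{\pm1\}^{q\times n}$ satisfies $\Delta(A,0,w)\ge q/(15\sqrt n)$.*

*Proof:* See Appendix A.

We also record the case of two rows, which is a standard estimate for regular halfspaces.

**Corollary 1 (Distance and Angle).** *There is an absolute constant $C$ such that all nonzero $a,b\in\mathbb R^n$ satisfy*
$$\big|\operatorname{dist}(f_a,f_b)-\angle(a,b)/\pi\big|\le C\big(\tau(a)+\tau(b)\big).$$

*Proof:* Apply Theorem 2 with rows $a,b$ and a uniform sign vector. The signs of $\langle a,g\rangle$ and $\langle b,g\rangle$ differ with probability $\angle(a,b)/\pi$. ∎

## 5 Application to Property Testing

In this section, we apply the bounds of Section 4 to four testing problems. All of the lower bounds allow two-sided error.

### 5.1 Signed Majorities

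The signed majorities are the functions $f_\sigma$ with $\sigma\in\{\pm1\}^n$. They have a non-adaptive $\varepsilon$-tester with $O(\sqrt n)\cdot\operatorname{poly}(1/\varepsilon)$ queries [16]. We show that its dependence on $n$ is optimal.

**Theorem 4 (Query Complexity of Signed Majorities).** *For every fixed $0<\varepsilon<1/2$, the non-adaptive query complexity of $\varepsilon$-testing signed majorities is $\Theta(\sqrt n)$.*

*Proof:* See Appendix A.

For example, $o(\sqrt n)$ non-adaptive queries cannot tell a signed majority from a function that agrees with every signed majority on fewer than 51% of its inputs.

### 5.2 Isomorphism to Majority

Let $\mathcal M_{k,n}$ be the class of functions $\operatorname{sign}(\sum_{i\in S}x_i)$ with $S\subseteq[n]$ and $|S|=k$. Blais and O'Donnell [1] proved that non-adaptively testing this class takes $\Omega(k^{1/12})$ queries when $k/n$ is bounded away from $1$. Some such restriction is needed, since $\mathcal M_{n,n}$ contains only one function.

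**Theorem 5 (Query Complexity of Majority Isomorphism).** *Fix $0<\delta<1$ and $0<\varepsilon\le\sqrt\delta/110$. For all sufficiently large $k$ and all $n\ge k/(1-\delta)$, the non-adaptive query complexity of $\varepsilon$-testing $\mathcal M_{k,n}$ is $\Theta(\sqrt k)$. The implied constants depend only on $\delta$ and $\varepsilon$.*

*Proof:* See Appendix A for the lower bound and Appendix B for the upper bound.

The main content is the lower bound. The tester adapts the approach of [16], which estimates degree-one Fourier coefficients from pairs of nearby queries.

### 5.3 Weights from a Finite Set

Goldreich [10] asked about testing halfspaces whose weights come from an arbitrary fixed set, such as a range of small integers. Our lower bound holds for every such set with at least two elements.

**Theorem 6 (Lower Bound for Finite Weight Sets).** *For every finite $\Lambda\subset\mathbb R$ with $|\Lambda|\ge2$, there is an $\varepsilon>0$ such that non-adaptively $\varepsilon$-testing the class $\{f_t:t\in\Lambda^n\}$ requires $\Omega(\sqrt n)$ queries.*

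*Proof:* See Appendix A.

### 5.4 Monotonicity of Halfspaces

**Theorem 7 (Lower Bound for Monotonicity of Halfspaces).** *Every non-adaptive $0.08$-tester for monotonicity makes $\Omega(\sqrt n)$ queries, even if the input is promised to be a halfspace $f_a$ with $a\in\{-1,0,1,2,3\}^n$.*

*Proof:* See Appendix A.

This removes the loss in the exponent from [5]. It matches the $\tilde O(\sqrt n)$-query tester of Khot, Minzer and Safra [15] up to logarithmic factors.

## 6 Conclusions

We showed that the joint signs of arbitrarily correlated linear forms obey a Berry–Esseen theorem whose error is linear in the number of forms. We used this to determine, at fixed distance, the non-adaptive query complexity of testing signed majorities and of testing isomorphism to majority.

Three questions remain open here. We have not determined the best dependence on $\varepsilon$ in the testing bounds. We do not know whether Theorem 2 needs a logarithmic factor when the third moments are nonzero. We also do not address testers with a bounded number of adaptive rounds, a model studied in [2].

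## Appendix A: Proofs of Theorems

**Proof of Lemma 1.** The function $t\mapsto(1+t)^{-p}$ is convex and decreasing on $[0,\infty)$, and $\mathbb E|\langle a_i,w\rangle|\le\|a_i\|_2\le\sqrt n$. By Jensen's inequality and $r_n\ge\sqrt n\ge1$,
$$M\ge\sum_i\big(1+\sqrt n+|y_i|\big)^{-p}\ge\sum_i\big(3\max\{r_n,|y_i|\}\big)^{-p}.\tag{2}$$
The terms with $i\in R$ give $|R|\le(3r_n)^pM$.

For $i\notin R$, put $u=|y_i|/(B\sqrt n)$, so that $u^2>16\log(en)$. The variable $\langle a_i,z\rangle$ is $B\sqrt n$-subgaussian. By the Chernoff bound, the $i$th sign changes with probability at most
$$e^{-u^2/2}\le(en)^{-4}e^{-u^2/4}.$$
We have $(3|y_i|)^p\le9y_i^2=9B^2nu^2$ and $u^2e^{-u^2/4}\le4/e$. Hence this probability is at most
$$36e^{-5}B^2n^{-3}(3|y_i|)^{-p}\le B^2n^{-3}(3|y_i|)^{-p}.$$
Summing over $i\notin R$ and using (2) completes the proof. ∎

**Proof of Lemma 2.** If $P_{jj}=0$ for some $j$, then $Pe_j=0$, so $G$ does not depend on $z_j$ and we are done. Assume that all $P_{jj}$ are positive. Put
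$$K=2B,\qquad\alpha=2s/n,\qquad J=\{j:P_{jj}\le\alpha\}.$$
Then $K^2\alpha\le1/2$. Since $\operatorname{tr}P\le s$, we also have $|J|\ge n/2$.

*Step 1: Coefficient bounds.* Define numbers $\mu_{j,d}$ by expanding the entire function
$$\psi_j(t)=e^{-t^2/2}\,\mathbb Ee^{tw_j}=\sum_{d\ge0}\mu_{j,d}\frac{t^d}{\sqrt{d!}}.$$
The moment conditions give $\mu_{j,0}=1$ and $\mu_{j,d}=0$ for $1\le d\le m$. For complex $t$,
$$|\psi_j(t)|\le\exp\Big(\tfrac12(B^2-1)(\operatorname{Re}t)^2+\tfrac12(\operatorname{Im}t)^2\Big)\le e^{B^2|t|^2/2}.$$
For $d\ge1$, Cauchy's estimate on the circle $|t|=\sqrt d/B$ yields
$$|\mu_{j,d}|\le\sqrt{d!}\;e^{d/2}B^dd^{-d/2}\le K^d.\tag{3}$$

*Step 2: The effect of one replacement.* Fix $j\in J$. Put $\rho_j=\sqrt{P_{jj}}$, and let $u_j=Pe_j/\rho_j$, which is a unit vector in the range of $P$.

The vector $Pg^{(j)}$ is the sum of $\rho_jw_ju_j$ and an independent centered Gaussian with covariance $P-\rho_j^2u_ju_j^{\mathsf T}$. Its coordinate along $u_j$ therefore has the law of
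$$X_j=\rho_jw_j+\sqrt{1-\rho_j^2}\;g_1.$$
Its component orthogonal to $u_j$ is independent of this coordinate, and has the same law as the corresponding component of $Pg$.

By (3) and $K^2\rho_j^2\le1/2$, the series $\phi_j=\sum_{d\ge0}\mu_{j,d}\rho_j^dh_d$ converges in Gaussian $L^2$. By (1), for every real $\omega$,
$$\mathbb E\big[e^{\mathrm i\omega g_1}\phi_j(g_1)\big]=e^{-\omega^2/2}\psi_j(\mathrm i\rho_j\omega)=\mathbb Ee^{\mathrm i\omega X_j}.$$
By uniqueness of Fourier transforms, $\phi_j$ is the density of $X_j$ with respect to the standard Gaussian law. Since $G(z)=G(Pz)$, it follows that
$$\beta_j:=\mathbb EG(g^{(j)})-\mathbb EG(g)=\mathbb E[G(g)D_j],\qquad D_j=\sum_{d>m}\mu_{j,d}\rho_j^d\,h_d(\langle u_j,g\rangle).$$

*Step 3: Near orthogonality.* Let $D=\sum_{j\in J}\operatorname{sign}(\beta_j)D_j$. Since $\mathbb ED=0$ and $0\le G\le1$,
$$\sum_{j\in J}|\beta_j|=\mathbb E\big[(G(g)-\tfrac12)D\big]\le\tfrac12\big(\mathbb ED^2\big)^{1/2}.\tag{4}$$
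We have $\rho_j\rho_l\langle u_j,u_l\rangle=P_{jl}$, so (1) gives
$$\mathbb E[D_jD_l]=\sum_{d>m}\mu_{j,d}\,\mu_{l,d}\,P_{jl}^{\,d}.$$
For $j,l\in J$ we have $|P_{jl}|\le\rho_j\rho_l\le\alpha$. Also, $\sum_{j,l}P_{jl}^2=\operatorname{tr}P\le s$. Together with (3), these facts give
$$\mathbb ED^2\le\sum_{d>m}K^{2d}\sum_{j,l\in J}|P_{jl}|^d\le s\sum_{d>m}K^{2d}\alpha^{d-2}\le2sK^{2m+2}\alpha^{m-1}=2^mK^{2m+2}\frac{s^m}{n^{m-1}}.$$
By (4) and $|J|\ge n/2$, some $j\in J$ satisfies
$$|\beta_j|\le2^{m/2}K^{m+1}s^{m/2}n^{-(m+1)/2}.$$
Finally, $2^{m/2}(2B)^{m+1}\le48B^4$ for $m\le3$. ∎

**Proof of Theorem 1.** Take $(m,p)=(3,5/4)$ in case (a), and $(m,p)=(2,1)$ in case (b). Since $r_n^{5/4}=o(n)$, we can choose $\eta=\eta(B)\in(0,1]$ such that
$$(3r_n)^{5/4}\,\eta\le\frac n{16B^2}\qquad\text{for all }n\ge1.\tag{5}$$
Define $c_0=1/\eta$ and $c_n=c_{n-1}+b_n$, where
$$b_n=48B^4(3r_n)^{pm/2}n^{-(m+1)/2}+2B^2n^{-3}.$$
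We prove by induction on $n$ that
$$\Delta(A,y,w)\le c_n\,M_p(A,y,w)\tag{6}$$
for all $A\in[-1,1]^{q\times n}$, all $y$, and all $(B,m)$-admissible $w$. For $n=0$, both patterns equal $\operatorname{sign}(y)$.

Let $n\ge1$ and write $M=M_p(A,y,w)$. If $M>\eta$, then $c_nM>1$ and (6) is trivial. Assume that $M\le\eta$. Fix $\varphi:\{\pm1\}^q\to\{0,1\}$ and put $F(z)=\varphi(\operatorname{sign}(y+Az))$. It suffices to show that $|\mathbb EF(w)-\mathbb EF(g)|\le c_nM$.

Let $R$ be as in Lemma 1. Define $G$ in the same way as $F$, but with the $i$th sign replaced by the constant $\operatorname{sign}(y_i)$ for every $i\notin R$. Then $G(z)$ depends only on the projection of $z$ onto the span of $\{a_i:i\in R\}$. By Lemma 1 and (5), this span has dimension at most
$$s=|R|\le(3r_n)^pM\le\frac n{16B^2}.$$
Let $j$ be the index that Lemma 2 gives for $G$.

Both $g$ and $g^{(j)}$ have independent $B$-subgaussian coordinates. By Lemma 1, under either vector, $F$ and $G$ differ with probability at most $B^2n^{-3}M$. Since $M^{m/2}\le M$, we obtain
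$$\big|\mathbb EF(g^{(j)})-\mathbb EF(g)\big|\le48B^4\frac{s^{m/2}}{n^{(m+1)/2}}+2B^2n^{-3}M\le b_nM.\tag{7}$$

The index $j$ is not random: it depends only on $A$, $y$, $\varphi$ and the law of $w$. Let $v$ be the $j$th column of $A$, and let $A'$ and $w'$ be obtained by deleting column $j$ and coordinate $j$. The vector $w'$ is admissible and independent of $w_j$. We condition on $w_j=t$ and apply the induction hypothesis to $(A',y+tv,w')$. Averaging over $t$ gives
$$\big|\mathbb EF(w)-\mathbb EF(g^{(j)})\big|\le c_{n-1}\,\mathbb E_{t\sim w_j}M_p(A',y+tv,w')=c_{n-1}M.\tag{8}$$
The last equality follows from the definition of $M_p$ and Fubini's theorem. Adding (7) and (8) proves (6).

In case (a), $b_n=O_B\big(n^{-17/16}\log^{15/16}(en)\big)$, so the sequence $c_n$ is bounded. In case (b), $b_n=O_B\big(n^{-1}\log^{1/2}(en)\big)$, so $c_n=O_B(\log^{3/2}(en))$. ∎

**Proof of Theorem 2.** Dividing $a_i$ and $y_i$ by $\|a_i\|_\infty$ changes neither the sign patterns nor $\tau(a_i)$. We may therefore assume that $\|a_i\|_\infty=1$ for all $i$.

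Fix a row, and put $Y=y_i+\langle a_i,w\rangle$ and $\sigma=\|a_i\|_2=1/\tau(a_i)\in[1,\sqrt n]$. Subgaussianity gives $\mathbb E|w_j|^3=O_B(1)$, and we have $\sum_j|a_{ij}|^3\le\sigma^2$. By the Berry–Esseen theorem, there is a $C=C(B)$ such that
$$\Pr[|Y|\le t]\le\min\{1,\ C(1+t)/\sigma\}\qquad\text{for all }t\ge0.\tag{9}$$
We insert this into the identity
$$\mathbb E(1+|Y|)^{-p}=\int_0^\infty p(1+t)^{-p-1}\Pr[|Y|\le t]\,dt.\tag{10}$$
For $p=5/4$, the integral is at most $5C/\sigma$. For $p=1$, splitting it at $1+t=\sigma$ gives the bound $(1+C\log\sigma)/\sigma$. We sum over the rows and apply Theorem 1. ∎

**Proof of Theorem 3.** Let $\ell=\lfloor q/2\rfloor$, and take $\ell$ distinct rows $a_1,\dots,a_\ell$ of a Hadamard matrix of order $n$. Let $A$ have the rows $\pm a_1,\dots,\pm a_\ell$, with one row repeated if $q$ is odd. The signs for $a_i$ and $-a_i$ both equal $1$ exactly when the $i$th form vanishes. Thus the sign pattern determines whether some form vanishes. Under $g$, this event has probability zero.

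For even $N$, let $\pi_N=\binom N{N/2}2^{-N}$, so that $(2N)^{-1/2}\le\pi_N\le N^{-1/2}$. Under $w$, each form vanishes with probability $\pi_n$. Two distinct rows $a_i,a_{i'}$ agree in exactly $n/2$ positions. Both forms vanish exactly when the partial sums over these positions and over their complement both vanish, which has probability $\pi_{n/2}^2\le2/n$. By Bonferroni's inequality and $q/3\le\ell\le\sqrt n/2$,
$$\Delta(A,0,w)\ge\frac\ell{\sqrt{2n}}-\frac{\ell^2}n\ge\frac\ell{5\sqrt n}\ge\frac q{15\sqrt n}.\qquad∎$$

The testing lower bounds use two more lemmas. The first is the usual form of Yao's principle.

**Lemma 3 (Indistinguishability).** *Let $f_{\rm yes}$ be a random member of a class, and let $f_{\rm no}$ be a random function that is $\varepsilon$-far from the class with probability at least $0.9$. If the class has a non-adaptive $\varepsilon$-tester with $q$ queries, then there are $q$ fixed points at which the answer vectors of $f_{\rm yes}$ and $f_{\rm no}$ have total variation distance at least $1/4$.*

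*Proof:* The two acceptance probabilities differ by at least $2/3-(0.9/3+0.1)>1/4$. Some fixing of the tester's random choices preserves this difference. ∎

**Lemma 4 (Gaussian Vectors Are Spread Out).** *Fix an integer $h\ge1$. With probability $1-o(1)$ as $\ell\to\infty$, a standard Gaussian $g\in\mathbb R^\ell$ has Euclidean distance at least $\sqrt\ell/(6h)$ from every vector with at most $h$ distinct entries.*

*Proof:* An interval of length $1/(2h)$ has Gaussian measure at most $0.2/h$. By the Glivenko–Cantelli theorem, with probability $1-o(1)$ every such interval contains at most $\ell/(2h)$ entries of $g$. Then, for any $h$ real numbers, at least $\ell/2$ entries are farther than $1/(4h)$ from all of them. The distance is therefore at least $\sqrt{\ell/2}/(4h)\ge\sqrt\ell/(6h)$. ∎

**Proof of Theorem 4.** The upper bound is from [16]. For the lower bound, choose $0<\beta<1/4$ with $\arccos(2\sqrt\beta)/\pi>\varepsilon$. Let $w$ be uniform on $\{\pm1\}^n$. Let $v$ have independent coordinates that equal $\pm\beta^{-1/2}$ with probability $\beta/2$ each, and $0$ otherwise. Both vectors are $(\beta^{-1/2},3)$-admissible, and $f_w$ is always a signed majority.

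With probability $1-o(1)$, the number $N$ of nonzero entries of $v$ lies in $[\beta n/2,4\beta n]$. In that case, every $\sigma\in\{\pm1\}^n$ satisfies
$$\cos\angle(v,\sigma)\le\frac{\|v\|_1}{\|v\|_2\sqrt n}=\sqrt{N/n}\le2\sqrt\beta.$$
Since $\tau(v)=N^{-1/2}$ and $\tau(\sigma)=n^{-1/2}$, Corollary 1 shows that $f_v$ is $\varepsilon$-far from all signed majorities once $n$ is large.

For queries that form the rows of $A\in\{\pm1\}^{q\times n}$, the answer vectors are $\operatorname{sign}(Aw)$ and $\operatorname{sign}(Av)$. By Theorem 2, both are within $O_\varepsilon(q/\sqrt n)$ of $\operatorname{sign}(Ag)$ in total variation. Lemma 3 gives $q=\Omega_\varepsilon(\sqrt n)$. ∎

**Proof of the lower bound in Theorem 5.** Put $\ell=\min\{k,n-k\}\ge\delta k$. Choose uniformly at random $\ell$ ordered pairs $(i_j,i_j')$ of coordinates and a set $H$ of $k-\ell$ further coordinates, all distinct. This uses $k+\ell\le n$ coordinates. For $z\in\mathbb R^\ell$, define $t(z)\in\mathbb R^n$ by
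$$t(z)_{i_j}=\frac{1+z_j}2,\qquad t(z)_{i_j'}=\frac{1-z_j}2,$$
with entries $1$ on $H$ and $0$ elsewhere. If $w$ is uniform on $\{\pm1\}^\ell$, then $t(w)$ is the indicator of a uniformly random $k$-set $S$. We take $f_{\rm yes}=f_{t(w)}$ and $f_{\rm no}=f_{t(g)}$.

*Distance from the class.* With probability $1-o(1)$ as $k\to\infty$, we have $k/2\le\|t(g)\|_2^2\le2k$ and $\tau(t(g))=o(1)$. Every multiple of an indicator vector has at most two distinct entries. By Lemma 4, applied to the coordinates $i_1,\dots,i_\ell$, with probability $1-o(1)$ all such multiples are at distance at least $\sqrt\ell/24$ from $t(g)$. The sine of the angle between $t(g)$ and any indicator of a $k$-set is then at least $\sqrt\delta/34$. By Corollary 1, the distance from $f_{\rm no}$ to $\mathcal M_{k,n}$ is at least $\sqrt\delta/(34\pi)-o(1)$. This exceeds $\sqrt\delta/110$ for large $k$.

*Distance between the answers.* For a query $x$, the function $z\mapsto\langle t(z),x\rangle$ is affine, with coefficients $(x_{i_j}-x_{i_j'})/2\in\{-1,0,1\}$. We condition on the pairs and on $H$, apply Theorem 1(a), and average. By convexity of total variation, the answer vectors are at distance at most
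$$C\sum_{\text{queries }x}\mathbb E(1+|Y_x|)^{-5/4},\qquad Y_x=\sum_{i\in S}x_i,$$
where $C$ is an absolute constant.

Let $\bar x=\frac1n\sum_ix_i$. The variable $Y_x$ has mean $k\bar x$ and variance
$$\sigma^2=k(1-\bar x^2)\frac{n-k}{n-1}\le k.$$

- If $|\bar x|\ge1/2$, Chebyshev's inequality gives $\Pr[|Y_x|\le k/4]\le16/k$. The query then contributes $O(1/k)$.
- If $|\bar x|<1/2$, then $\sigma^2\ge3\delta k/4$. The variable $(Y_x+k)/2$ is hypergeometric, so it has the law of a sum of independent Bernoulli variables. The Berry–Esseen theorem gives (9) for $Y_x$ with an absolute constant. By (10), the query contributes $O(1/\sqrt{\delta k})$.

The total is $O(q/\sqrt{\delta k})$, and Lemma 3 gives $q=\Omega(\sqrt{\delta k})$. ∎

**Proof of Theorem 6.** Write two distinct elements of $\Lambda$ as $\mu\pm\rho$ with $\rho>0$. Let $w$ be uniform on $\{\pm1\}^n$. We give $f_{\rm yes}$ the weights $\mu\mathbf 1+\rho w\in\Lambda^n$, and give $f_{\rm no}$ the weights $a=\mu\mathbf 1+\rho g$. For a query matrix $A$, Theorem 2 with $y=(\mu/\rho)A\mathbf 1$ shows that the answer vectors are within $O(q/\sqrt n)$. By Lemma 3, it remains to show that $f_a$ is far from the class.

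With probability $1-o(1)$, we have $\|a\|_2^2\le2(\mu^2+\rho^2)n$ and $\tau(a)=o(1)$, and the conclusion of Lemma 4 holds with $h=|\Lambda|$. Every multiple of a vector $t\in\Lambda^n$ is then at distance at least $\rho\sqrt n/(6h)$ from $a$. Hence there is a constant $\gamma=\gamma(\Lambda)\in(0,\pi/2]$ such that $\angle(a,t)\ge\gamma$ for all nonzero $t\in\Lambda^n$. Put $\tau_0=\gamma/(4\pi C)$, with $C$ from Corollary 1.

If $t\ne0$ and $\tau(t)\le\tau_0$, then Corollary 1 gives $\operatorname{dist}(f_a,f_t)>\gamma/(2\pi)$ for large $n$.

Otherwise, $t$ has $O_\Lambda(1)$ nonzero entries. Fixing the corresponding coordinates of $x$ determines $f_t(x)$. By the Berry–Esseen theorem, $f_a(x)$ then takes each value with conditional probability $1/2+o(1)$. Thus $\operatorname{dist}(f_a,f_t)=1/2+o(1)$, uniformly over such $t$. We may therefore take $\varepsilon=\gamma/(2\pi)$. ∎

**Proof of Theorem 7.** Let $w$ be uniform on $\{\pm1\}^n$. Let $v$ have independent coordinates that equal $-2,0,2$ with probabilities $1/8,3/4,1/8$. Both vectors are $(2,3)$-admissible. The function $f_{\rm yes}=f_{\mathbf 1+w}$ has weights in $\{0,2\}$, so it is monotone. The function $f_{\rm no}=f_{\mathbf 1+v}$ has weights in $\{-1,1,3\}$. Two applications of Theorem 2 with $y=A\mathbf 1$ show that their answer vectors are within $O(q/\sqrt n)$.

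Fix $v$ and put $N=\{j:v_j=-2\}$. Then $f_{\rm no}=\operatorname{sign}(T-Z)$, where
$$Z=\sum_{j\in N}x_j,\qquad T=\sum_{j\notin N}(1+v_j)x_j.$$
Let $h$ be monotone, and condition on the coordinates outside $N$. Let $\theta$ and $\theta'$ be the conditional probabilities that $f_{\rm no}=1$ and that $h=1$. The first event is decreasing and the second is increasing. By the Harris inequality, the conditional probability that $f_{\rm no}\ne h$ is at least
$$\theta+\theta'-2\theta\theta'\ge\min\{\theta,1-\theta\}\ge\Pr\big[Z>|T|\ \big|\ T\big].$$
The last step uses the symmetry of $Z$. Averaging gives $\operatorname{dist}(f_{\rm no},h)\ge\Pr[Z>|T|]$.

With probability $1-o(1)$ over $v$, the independent sums $Z$ and $T$ have variances $(1/8+o(1))n$ and $(15/8+o(1))n$. The central limit theorem then gives
$$\Pr[Z>|T|]=\frac1\pi\arctan\frac1{\sqrt{15}}+o(1)=\frac1\pi\arcsin\frac14+o(1).$$
Since $\pi^{-1}\arcsin(1/4)>0.0804$, Lemma 3 completes the proof. ∎

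## Appendix B: A Tester for Majority Isomorphism

We prove the upper bound in Theorem 5. Let $\kappa=\sqrt{2/\pi}$, let $\hat f(S)=\mathbb E[f(x)\prod_{i\in S}x_i]$, and write $\hat f(i)$ for $\hat f(\{i\})$. A *trial* with parameter $L\ge1$ proceeds as follows.

1. Choose $T\subseteq[n]$ by including each coordinate independently with probability $1/k$. Choose independent uniform $z^1,z^2\in\{\pm1\}^n$, and let $z^3$ be their entrywise product.
2. For $r=1,2,3$ and $x\in\{\pm1\}^{[n]\setminus T}$, put
$$\xi_r(x)=\tfrac12\big(f(z^r_T,x)-f(-z^r_T,x)\big),\qquad D_r=\sqrt k\,\mathbb E_x\xi_r,\qquad I_r=\sqrt k\,\mathbb E_x|\xi_r|.$$
Compute empirical versions $\hat D_r$ and $\hat I_r$ from $\lceil L\sqrt k\rceil$ independent uniform choices of $x$.
3. Output $W=(\hat D_1,\hat D_2,\hat D_3)$ if all $\hat I_r\le\sqrt L$. Otherwise output $W=\bot$, an isolated point adjoined to $\mathbb R^3$.

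A trial makes $O(L\sqrt k)$ non-adaptive queries.

**Accuracy of a trial.** Given $T,z^1,z^2$, both $\hat D_r$ and $\hat I_r$ have variance at most $I_r/L$. If $I_r\le2\sqrt L$, Chebyshev's inequality gives $\Pr[|\hat D_r-D_r|>L^{-1/8}]\le2L^{-1/4}$. If $I_r>2\sqrt L$, it gives $\Pr[\hat I_r\le\sqrt L]\le2L^{-3/2}$. Thus, for every $f$,
$$\Pr\big[W\ne\bot\text{ and }\|W-D\|_\infty>L^{-1/8}\big]\le6L^{-1/4}.\tag{11}$$

Define the independent random vectors
$$\zeta_i=\mathbf 1[i\in T]\,\sqrt k\,\hat f(i)\,(z^1_i,z^2_i,z^3_i).$$
We have $D_r=\sqrt k\sum_S\hat f(S)\prod_{i\in S}z^r_i$, where the sum is over the subsets $S\subseteq T$ of odd size. By Parseval's identity,
$$\mathbb E\Big\|D-\sum_i\zeta_i\Big\|_2^2\le3k\sum_{|S|\ge3}k^{-|S|}\hat f(S)^2\le3k^{-2}.\tag{12}$$

Let $\nu$ be the uniform probability measure on the four points $\kappa(a,b,ab)$ with $a,b\in\{\pm1\}$. Let $Z$ be the sum of a Poisson$(1)$ number of independent samples from $\nu$.

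**Claim 1.** *If $f\in\mathcal M_{k,n}$, then $W\to Z$ in law as $k,L\to\infty$, uniformly in $n$ and $f$.*

*Proof:* The law of $W$ depends only on $k$ and $L$. For each of the $k$ relevant coordinates, $\hat f(i)$ is the probability that flipping coordinate $i$ changes $f$. It satisfies $\sqrt k\hat f(i)\le1$ and $\sqrt k\hat f(i)\to\kappa$. The other $\hat f(i)$ vanish. The Poisson limit theorem gives $\sum_i\zeta_i\to Z$.

Flipping the coordinates of $T$ one at a time shows that $\mathbb EI_r\le k^{-1/2}\sum_i\hat f(i)\le1$. By Markov's inequality, $\Pr[W=\bot]\le3/\sqrt L$. The claim now follows from (11) and (12). ∎

**Claim 2.** *Consider any sequence of instances $(f,n,k,L)$ with $k\le n$ and $k,L\to\infty$. If $W\to Z$ in law, then the distance from $f$ to $\mathcal M_{k,n}$ tends to zero.*

*Proof:* By (11) and (12), $\sum_i\zeta_i\to Z$ in law. Each $\zeta_i$ is nonzero with probability at most $1/k$.

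We use the convergence theorem for null arrays [14, Chapter 15]. It states that if sums of independent, uniformly negligible random vectors converge to an infinitely divisible law with Lévy measure $\nu$, then the sums of their laws converge vaguely to $\nu$ away from the origin.

Apply this to the open $\ell_\infty$-ball of radius $\eta<\kappa/2$ around $\kappa(1,1,1)$. This ball has $\nu$-measure $1/4$, and its boundary has $\nu$-measure zero. Since $z^1_iz^2_iz^3_i=1$, the vector $\zeta_i$ lies in the ball with probability $1/(4k)$ if $|\sqrt k\hat f(i)-\kappa|<\eta$, and with probability zero otherwise. Hence $(1+o(1))k$ coordinates satisfy this inequality.

Add or remove $o(k)$ coordinates to obtain a $k$-set. By Cauchy–Schwarz and Parseval's identity, this changes the sum of the $\hat f(i)$ by $o(\sqrt k)$. Now let $S$ be a $k$-set that maximizes $\sum_{i\in S}\hat f(i)$, and put $U=k^{-1/2}\sum_{i\in S}x_i$. Since $\eta$ was arbitrary, $\liminf\mathbb E[fU]\ge\kappa$. As $\mathbb E|U|\to\kappa$,
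$$2\,\mathbb E\big[|U|\,\mathbf 1[f\ne\operatorname{sign}U]\big]=\mathbb E|U|-\mathbb E[fU]\to0.$$
The variable $U$ converges in law to a standard Gaussian, so $\Pr[f\ne\operatorname{sign}U]\to0$. ∎

**The tester.** Fix a sequence of continuous functions $\chi_1,\chi_2,\dots:\mathbb R^3\cup\{\bot\}\to[0,1]$ whose expectations determine convergence in law. There is an $N=N(\varepsilon)$ with the following property. Whenever $k,L\ge N$ and
$$|\mathbb E\chi_j(W)-\mathbb E\chi_j(Z)|\le3/N\qquad\text{for all }j\le N,$$
the function $f$ is within distance $\varepsilon$ of $\mathcal M_{k,n}$. Otherwise, taking one counterexample for each $N$ would contradict Claim 2.

By Claim 1, we can next fix $L\ge N$ and $k_0\ge N$ so that, for $k\ge k_0$, every member of $\mathcal M_{k,n}$ has all of these deviations at most $1/N$.

The tester runs $O(N^2\log(eN))$ independent trials. With probability at least $2/3$, they estimate all $N$ expectations to within $1/N$. The tester accepts if every estimate is within $2/N$ of $\mathbb E\chi_j(Z)$. It is therefore a non-adaptive $\varepsilon$-tester for $k\ge k_0$, and it makes $O_\varepsilon(\sqrt k)$ queries. ∎
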